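# The Hecke algebra parameters of a Bernstein block are powers of q

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lusztig conjectured that the parameters of the affine Hecke algebra of every Bernstein block of a reductive p-adic group are integral powers of the residue cardinality q. We prove this for all connected reductive groups over all non-archimedean local fields. It follows that cuspidal reducibility points and the exponents of discrete series are always rational. We also prove the finer part of the conjecture, that the parameters are those of a unipotent block, for the quaternionic classical groups.

## 1. Introduction

### 1.1 The conjecture

Let F be a non-archimedean local field with q = p^e residue classes. Let G be a connected reductive F-group. We use the same letter for a group and its F-points. Representations are smooth and complex.

Let M be a Levi subgroup with maximal split central torus A_M, and let σ be an irreducible supercuspidal representation of M. A reduced root α of A_M determines a Levi subgroup M_α in which M is maximal. It also determines Harish-Chandra's function μ^α on the unramified twists of σ. Let Σ be the set of α for which μ^α is not constant.

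Write M¹ for the subgroup generated by the compact subgroups of M. Write M_σ for the common kernel of the unramified characters that fix σ. For α ∈ Σ, let h_α be the generator of (M_σ ∩ M_α¹)/M¹ ≅ ℤ with |α(h_α)| > 1, and put X(σ⊗χ) = χ(h_α).

By Silberger ([Si80]; see [So25, §1]), we may replace σ by a unitary unramified twist, fixed by the reflection s_α, so that μ^α is a positive multiple of

$$\Phi(X)=\frac{(1-X^2)^2}{(1-AX+X^2)(1+BX+X^2)},\qquad A=q_\alpha+q_\alpha^{-1},\quad B=q_{*}+q_{*}^{-1}. \tag{1}$$

Here q_α and q_∗ are real numbers with q_α > 1 and q_α ≥ q_∗ ≥ 1. Put

$$q_0=q_\alpha q_*=q^{\lambda(\alpha)},\qquad q_1=q_\alpha/q_*=q^{\lambda^*(\alpha)}.$$

The h_α form a root system Σ^∨. The affine Hecke algebra with this root system and with labels λ, λ* governs the Bernstein block of (M,σ) [So22]. A priori the labels are only real numbers.

**Conjecture** (Lusztig [Lu20], as formulated in [So25]).

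1. All labels λ(α), λ*(α) are integers.
2. On each irreducible component of Σ^∨, the labels agree with those of a unipotent block, as listed in [Lu95, Lu02].

In (2) a common positive integer factor is allowed. Such a factor is produced by unramified restriction of scalars.

### 1.2 Previous results

Solleveld [So25], building on work of Heiermann, Mœglin, Sécherre–Stevens and others, proved the conjecture for:

- principal series of quasi-split groups;
- groups of classical type, except those defined by forms over quaternion algebras;
- types G₂, F₄, E₆ and ³D₄.

Ohara [Oh], using [AFMO], proved a version of it when G splits over a tame extension and p does not divide the order of the absolute Weyl group. For generic σ, the function μ^α is given by Shahidi's γ-factors [Sh].

For arbitrary G and σ, the work of Kazhdan, Solleveld and Varshavsky [KSV] implies that q_α and q_∗ are algebraic numbers. To our knowledge, even the rationality of the labels was not known in general.

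### 1.3 New results

**Theorem A.** Part (1) of the conjecture holds for every F, every G and every Bernstein block.

This also gives part (2) for all components that are simply laced or of rank one, by [So25, Table 1].

**Corollary B.**

(a) Let P = MN be a maximal parabolic subgroup and σ a unitary irreducible supercuspidal representation of M. If s is real and I_P^G(σ⊗δ_P^s) is reducible, then s is rational.

(b) Let G be semisimple and π an irreducible square-integrable representation. Let Q be a parabolic subgroup with Levi factor L. Every eigenvalue of a central element of L on the Jacquet module r_Q(π) is a root of unity times a rational power of q.

**Theorem C.** Let char F = 0. Part (2) holds for every group isogenous to the special unitary group of a hermitian or skew-hermitian form over the quaternion division algebra.

These are the classical groups left open in [So25]. The result passes to the corresponding groups over local function fields by [So25, Theorem D]. We do not prove part (2) for non-simply-laced components in groups of type E₇ and E₈.

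### 1.4 Method

In [Lu02, 1.3, 10.5, 10.6], Lusztig measures the growth of a module by an arbitrary homomorphism ζ: ℂ^× → ℝ in place of log|·|. By varying ζ he constrains the weights arithmetically. For his geometric Hecke algebras, the weights of square-integrable modules are roots of unity times powers of √q. Corollary B(b) extends this, with rational powers, to all discrete series.

We apply this idea to the unknown parameters themselves. The proof of Theorem A has three steps, and uses neither types nor a classification of groups.

1. Taking for ζ the ℓ-adic valuations, we show that q₀ and q₁ are units away from p (§3). On the group side, ℓ-adic temperedness is due to Dat [Da05].
2. The Plancherel formula and the structure of K₀ show that q₀ and q₁ are rational (§4). So they are powers of p.
3. We prove that 1/μ^α is congruent to a constant modulo q − 1 (§5). This forces them to be powers of q. The congruence is a form of Smith theory, in the spirit of Treumann–Venkatesh [TV], applied to intertwining integrals.

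Besides standard harmonic analysis, Theorem A uses three results. All hold in any characteristic. The Haar measure on G is chosen to give compact open subgroups rational volume.

**(I)** [DHKM, Cor. 1.6] Let ℓ ≠ p. If an irreducible $\overline{\mathbb Q}_\ell$-representation of G has an admissible G-stable $\overline{\mathbb Z}_\ell$-lattice, then so does its supercuspidal support.

**(II)** [BL, Cor. 1.2] The Grothendieck group K₀ of finitely generated projective smooth G-modules is generated by modules compactly induced from compact open subgroups. The rational version is due to Dat [Da00].

**(III)** [SS, Me] For G semisimple, the formal degree of a square-integrable representation is rational. Indeed, it equals the value at 1 of the Euler–Poincaré function of the representation.

## 2. Reduction to rank one

Fix α ∈ Σ. The numbers q₀, q₁ depend only on M_α. So assume that G = M_α and that P = MN is a maximal parabolic subgroup.

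**Lemma 2.1.** It suffices to prove Theorem A for G semisimple.

*Proof.* Let G′ be the derived group. The restriction of σ to M ∩ G′ is a finite sum of irreducible supercuspidal representations [Si79a]. Let σ′ be one of them. The intertwining integrals for G and G′ are the same. Hence μ(σδ_P^s) and μ(σ′δ_P^s) are proportional as functions of s ∈ ℂ.

Since Φ(X) = Φ(X⁻¹), we may write X = exp(cs) and X′ = ±exp(c′s) with c, c′ > 0. The zeros of μ(σδ_P^s) form the set (2πi/c)ℤ if q_∗ = 1, and the set (πi/c)ℤ otherwise.

If q_∗ and q′_∗ are both equal to 1, or both exceed 1, then c = c′. Comparing poles shows that the parameters agree.

If q_∗ = 1 < q′_∗, then c = 2c′, and comparing poles gives q′_α = q′_∗ = √q_α. Thus (q₀,q₁) = (q_α,q_α) and (q′₀,q′₁) = (q_α,1). The remaining case is symmetric.

In all cases the two pairs generate the same subgroup of ℝ^×. ∎

In the rest of this section and in §§3–4, G is semisimple. The reflection s_α fixes σ and inverts A_M. So the central character of σ has finite order.

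Let σ_X be the twist of σ with coordinate X ∈ ℂ^×, and put I_X = I_P^G(σ_X). We use the following standard facts [Ca, Si79b, So25].

- The Jacquet module r_P(I_X) has composition factors σ_X and σ_{1/X}. The Jacquet modules along proper parabolic subgroups not conjugate to P vanish.
- For |X| ≠ 1, the representation I_X is reducible exactly when X is a pole of Φ. It then has two constituents, with Jacquet modules σ_X and σ_{1/X}. Exactly one of them is square-integrable.
- These are all the square-integrable representations of the block. Call them δ₊, for X = q_α^{±1}, and δ₋, for X = −q_∗^{±1}. The latter exists only if q_∗ > 1.
- The Bernstein centre of the block is ℂ[X + X⁻¹].

Fix a ∈ A_M which strictly contracts N and acts trivially on σ. It acts on σ_X by X^{±k}, for a fixed sign and a fixed integer k > 0.

Given a prime ℓ ≠ p, we choose a field isomorphism $\mathbb C\cong\overline{\mathbb Q}_\ell$. We write 𝒪 ⊂ ℂ for the resulting valuation ring and 𝔪 for its maximal ideal.

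## 3. The parameters are units away from p

**Proposition 3.1.** For every ℓ ≠ p, both q_α and q_∗ lie in 𝒪^×.

*Proof.* Otherwise Φ has a pole X ∉ 𝒪^×. Since δ_P(a)^{1/2} is a unit, one constituent π of I_X has the property that a acts on the unnormalized Jacquet module π_N by a scalar in 𝔪. In Lusztig's language, π is square-integrable with respect to the ℓ-adic valuation.

We claim that every smooth matrix coefficient of π is ℓ-adically bounded. Choose a minimal parabolic subgroup inside P and a maximal split torus A₀ ⊂ M inside it. By the Cartan decomposition, it suffices to bound coefficients on

$$A_0^+=\{b\in A_0: |\beta(b)|\le 1\text{ for all simple roots }\beta\}.$$

Fix a coefficient. By [Ca, Thm. 4.3.3], there is an ε > 0 with the following property. On the part of A₀⁺ where |β(b)| < ε, the coefficient equals a coefficient of the Jacquet module along the maximal parabolic subgroup attached to β.

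That Jacquet module vanishes unless the parabolic subgroup is P. So on A₀⁺ the coefficient is supported in Ω·{aⁿ : n ≥ 0}, with Ω compact. It remains to bound finitely many sequences ⟨π(aⁿ)v, v^∨⟩. Each is eventually geometric with ratio in 𝔪. This proves the claim.

Now π has a model π_E over a finite extension E of ℚ_ℓ [Vi, II.4]. Fix a nonzero smooth linear form v^∨ on π_E and put

$$\mathcal L=\{v\in\pi_E:\ \langle\pi(g)v,v^\vee\rangle\in\mathcal O_E\ \text{ for all }g\in G\}.$$

This module is G-stable. It spans π_E by the claim, and it contains no E-line because π is irreducible. Since E is complete, ℒ meets each finite-dimensional subspace of π_E in a lattice. Thus π has an admissible stable lattice.

By (I), so does σ_X. Hence X^k is a unit, a contradiction. ∎

## 4. The parameters are rational

**Proposition 4.1.** The numbers q₀ and q₁ are rational.

*Proof.* Put

$$r_+=\frac{q_0q_1-1}{(q_0+1)(q_1+1)},\qquad r_-=\frac{q_0-q_1}{(q_0+1)(q_1+1)}.$$

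Then

$$r_++r_-=\frac{q_0-1}{q_0+1},\qquad r_+-r_-=\frac{q_1-1}{q_1+1}.$$

So it suffices to show that r₊ and r₋ are rational.

The poles of Φ(X)/X in the closed unit disc are 0, 1/q_α and −1/q_∗. Direct calculation gives the residues 1, −r₊ and −r₋. If q_∗ = 1, the last pole is absent and r₋ = 0.

Let d_± be the formal degree of δ_±, with d₋ = 0 if q_∗ = 1. By the Plancherel formula [Wa, VIII.1.1], there is a κ > 0 such that

$$\varphi(1)=\kappa\oint_{|X|=1}\operatorname{tr}I_X(\varphi)\,\Phi(X)\frac{dX}{2\pi iX}+d_+\operatorname{tr}\delta_+(\varphi)+d_-\operatorname{tr}\delta_-(\varphi) \tag{2}$$

for every φ ∈ C_c^∞(G) belonging to the block.

*Step 1: d_± = 2κr_±.* This is the classical description of formal degrees as residues (compare [Si80, He]). We include a proof to fix the constant.

Take a compact open subgroup K with an Iwahori decomposition relative to P and with σ^{K∩M} ≠ 0. Let e_K be its idempotent and put T_n = e_K aⁿ e_K. For π admissible and n ≥ 1, the trace of π(T_n) equals the trace of aⁿ on (π_N)^{K∩M} [Ca, §4.1]. Up to the common factor δ_P(a)^{n/2} dim σ^{K∩M}, the traces of T_n on I_X, δ₊ and δ₋ are therefore

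$$X^{kn}+X^{-kn},\qquad q_\alpha^{-kn},\qquad (-q_*)^{-kn}.$$

For a polynomial g, let z_g be the element of the Bernstein centre that acts by g(X + X⁻¹) on our block and by zero on the other blocks. The function z_g ∗ e_K has compact support. Hence (z_g ∗ T_n)(1) = 0 for large n.

Apply (2) to z_g ∗ T_n, use the symmetry X ↦ X⁻¹, and take residues. For large n this gives

$$(d_+-2\kappa r_+)\,g(A)\,q_\alpha^{-kn}+(d_--2\kappa r_-)\,g(-B)\,(-q_*)^{-kn}=0 .$$

Since A ≠ −B and g is arbitrary, Step 1 follows.

*Step 2: κ is rational.* The trace φ ↦ φ(1) on C_c^∞(G) induces a homomorphism K₀ → ℂ. Its value on the module compactly induced from a representation τ of a compact open subgroup U is dim τ / vol(U). By (II), all its values are rational. In particular φ(1) ∈ ℚ for every idempotent φ.

Take for φ the component of e_K in our block. Then (2) gives

$$\kappa(1-r_+-r_-)\dim I_1^K+d_+\dim\delta_+^K+d_-\dim\delta_-^K\in\mathbb Q .$$

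By (III), d₊ and d₋ are rational. Hence so is κ(1 − r₊ − r₋), which equals κ − (d₊ + d₋)/2 by Step 1. So κ is rational, and therefore r_± = d_±/(2κ) are rational. ∎

Propositions 3.1 and 4.1 show that **q₀ and q₁ are integral powers of p**.

## 5. Congruences for the Plancherel measure

Fix ℓ ≠ p, and let 𝒪 be as in §2.

### 5.1 Two elementary lemmas

As in [MT], we invert polynomials whose extreme coefficients are units. Let R ⊂ ℂ(x) be the ring obtained from 𝒪[x,x⁻¹] by inverting all x − u with u ∈ 𝒪^×.

**Lemma 5.1.** Let r ∈ ℂ(x) have all its poles in 𝒪^× ∪ {0,∞}, and let n ≥ 1 be an integer. The following are equivalent:

- r ∈ nR;
- the Laurent coefficients of r at 0 lie in n𝒪;
- the Laurent coefficients of r at ∞ lie in n𝒪.

*Proof.* Choose a product D of factors x − u, with u ∈ 𝒪^×, such that Dr is a Laurent polynomial. Every such product is invertible both in 𝒪((x)) and in 𝒪((x⁻¹)). So each condition says that Dr ∈ n𝒪[x,x⁻¹]. ∎

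Next let U be a closed subgroup of a unipotent F-group. Let C be a nontrivial finite cyclic ℓ-group acting on U by continuous automorphisms, not necessarily faithfully. Let z ∈ C have order ℓ, and write C_u for the stabilizer of u ∈ U.

Fix a C-stable compact open subgroup U₀. Normalize Haar measures on U and on the fixed group U^z so that U₀ and U₀^z have volume 1.

**Lemma 5.2.** Let φ: U → 𝒪 be locally constant, compactly supported and C-invariant.

(a) $\int_U\varphi\equiv\int_{U^z}\varphi \pmod{|C|\mathcal O}$.

(b) If φ(u) ∈ |C_u|𝒪 for every u, then $\int_U\varphi\in|C|\mathcal O$.

*Proof.* Choose a C-stable open subgroup U₁ ⊂ U₀ under which φ is right invariant. It is a pro-p group.

A coset of U₁ that is stable under a subgroup C′ ⊂ C contains a C′-fixed point. Indeed, for every C-stable open U₂ ⊂ U₁, it splits into a p-power number of U₂-cosets. The ℓ-group C′ fixes one of them, and compactness gives a fixed point.

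(a) The z-stable cosets of U₁ therefore correspond bijectively to U^z/U₁^z. On the other cosets C acts freely. So the sums of φ over U/U₁ and over U^z/U₁^z are congruent modulo |C|. The same count shows that the units [U₀:U₁] and [U₀^z:U₁^z] are congruent. Dividing gives (a).

(b) On a coset with stabilizer C′, the value of φ is divisible by |C′|. The orbit of that coset has |C|/|C′| elements. Finally, vol(U₁) is a unit. ∎

### 5.2 A comparison theorem

Now let G be any connected reductive group. Let P = MN be a maximal parabolic subgroup, with opposite P⁻ = MN⁻. Let σ be an irreducible supercuspidal representation of M whose central character has finite order.

Fix an F-rational character ξ of M such that |ξ| is a positive power of δ_P. Put

$$\deg=\operatorname{val}\circ\,\xi,\qquad \chi_x(m)=x^{\deg m},\qquad \sigma(x)=\sigma\chi_x\delta_P^{-1/2}.$$

Thus I_P^G(σ(x)) is the unnormalized induction of σχ_x. Also δ_P^{1/2} = χ_y, where y is a rational power of q.

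Consider the operators

$$Jf(g)=\int_{N^-}f(n^-g)\,dn^-,\qquad J'f(g)=\int_Nf(ng)\,dn$$

on the representations induced from σ(x) along P and along P⁻, respectively. The first converges absolutely for small |x|, and the second for large |x|. Both continue rationally in x. Their composite J′J is a scalar j^G(x), proportional to 1/μ(σ(x)) [Wa, IV.1, IV.3].

Poles of J or J′ occur only where σ(x) is fixed by the nontrivial element of N_G(M)/M [Si79b, §5.4.2; Wa, IV.1.2]. At such a point the central character shows that x/y is a root of unity. So all poles in ℂ^× lie in 𝒪^×.

We use Haar measures for which compact open subgroups of N and N⁻ have volume in p^ℤ. This determines j^G up to a power of p.

If M ⊊ H ⊂ G with H connected reductive, then M is a maximal Levi subgroup of H. We define j^H in the same way, using P ∩ H and the same ξ. We also put j^M = 1.

Call ψ: M → ℂ an *integral coefficient* of σ if it is a finite sum of smooth matrix coefficients, takes values in 𝒪, and satisfies ψ(1) = 1. Integral coefficients exist. Indeed, a nonzero matrix coefficient of σ takes only finitely many values. Translate it so that its ℓ-adic absolute value is largest at 1, and rescale.

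**Proposition 5.3.** Let a nontrivial finite cyclic ℓ-group C act on G by F-automorphisms preserving M, N, N⁻, H and deg. Let z ∈ C have order ℓ. Assume that H contains N^z and (N⁻)^z, and that σ has a C-invariant integral coefficient ψ. Then j^G and j^H lie in R, and

$$j^G\equiv u\,j^H\pmod{|C|R}\quad\text{for some }u\in p^{\mathbb Z}.$$

*Proof.* Choose C-stable compact open subgroups N₀ ⊂ N and N₀⁻ ⊂ N⁻. Normalize measures so that these groups, their intersections with H, and their z-fixed subgroups all have volume 1. We prove the congruence with u = 1.

Define φ_x on G to be zero outside NMN⁻, and put

$$\varphi_x(n\,m\,n^-)=\psi(m)\,x^{\deg m}\,\mathbf 1_{N_0^-}(n^-).$$

This function is C-invariant. Its restriction to H is the analogous function for H.

Write ψ = Σ⟨σ(·)v_i, v_i^∨⟩. Then φ_x = Σ⟨f_{i,x}(·), v_i^∨⟩, where f_{i,x} ∈ I_P^G(σ(x)) is supported on PN₀⁻ and equals v_i on N₀⁻. Put

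$$h^G(n)=\sum_i\langle Jf_{i,x}(n),v_i^\vee\rangle\in\mathbb C(x)\qquad(n\in N).$$

Since ψ(1) = 1, we have

$$h^G(n)=\int_{N^-}\varphi_x(n^-n)\,dn^-\quad(|x|\text{ small}),\qquad j^G(x)=\int_Nh^G(n)\,dn\quad(|x|\text{ large}). \tag{3}$$

The same formulas hold for H. We evaluate the first integral coefficientwise at x = 0 and the second coefficientwise at x = ∞. Lemma 5.1 connects the two expansions.

*The inner integral.* The degree of the M-part of n⁻ in the Iwasawa decomposition for P tends to +∞ as n⁻ leaves compact sets. So, for fixed n, the coefficient of x^k in φ_x(n⁻n) is a locally constant, compactly supported, 𝒪-valued function of n⁻. It vanishes for k ≪ 0.

The integrals of these functions are the Laurent coefficients of h^G(n) at 0. By Lemma 5.1, h^G(n) ∈ R. Also h^G is C-invariant.

For n ∈ N^z, these functions of n⁻ are invariant under C_n, which contains z. Apply Lemma 5.2(a) with the group C_n, once on N⁻ and once on N⁻ ∩ H. The two groups have the same z-fixed subgroup. With Lemma 5.1 we obtain

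$$h^G(n)-h^H(n)\in|C_n|\,R\qquad(n\in N^z). \tag{4}$$

*The outer integral.* Let h_k^G(n) be the coefficient of x^k in the expansion of h^G(n) at ∞. It lies in 𝒪 and is C-invariant. It is locally constant in n, because the f_{i,x} are fixed by an open subgroup independent of x.

It also has compact support. Indeed, the Iwasawa decomposition for P⁻ expresses h^G(n) as x^{d(n)} times a complex linear combination of finitely many fixed rational functions. Here d(n) → −∞ as n leaves compact sets.

The second integral in (3) converges absolutely and uniformly on each sufficiently large circle. So the coefficient of x^k in j^G at ∞ is $\int_N h_k^G$. In particular j^G ∈ R. The same holds for H. Modulo |C|𝒪,

$$\int_Nh_k^G\equiv\int_{N^z}h_k^G\equiv\int_{N^z}h_k^H\equiv\int_{N\cap H}h_k^H .$$

The outer two congruences are Lemma 5.2(a). The middle one follows from (4), Lemma 5.1 and Lemma 5.2(b). A last application of Lemma 5.1 finishes the proof. ∎

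**Theorem 5.4.** If ℓ divides q − 1, then j^G ≡ u modulo (q − 1)R for some u ∈ p^ℤ.

*Proof.* Let C be the group of ℓ-power roots of unity in F. Then |C|R = (q − 1)R.

Choose a cocharacter ν of A_M whose weights on Lie N are positive. For d a power of ℓ, let G_d be the identity component of the centralizer of the image under ν of the d-th roots of unity. This is a connected reductive F-group containing M. Its Lie algebra is the sum of the ν-weight spaces of weight divisible by d. So G₁ = G, and G_d = M for large d.

The action of 𝔾_m on G_d through ν factors through the d-th power map. This gives a new action of 𝔾_m on G_d, with all weights divided by d. Restrict it to C.

The resulting action is trivial on M, so every integral coefficient is C-invariant. The identity component of the fixed group of z is G_{dℓ}. It contains the z-fixed points of N ∩ G_d and of N⁻ ∩ G_d, since ν or ν⁻¹ contracts these to 1.

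Proposition 5.3 therefore applies to each pair G_{dℓ} ⊂ G_d. Iterating reaches j^M = 1. ∎

### 5.3 Proof of Theorem A

Return to the situation of §2, and let ℓ be any prime dividing q − 1. The coordinate X of σ(x) is a unit times a nonzero power of x. Moreover j^G = c/Φ(X) for some constant c. By Theorem 5.4,

$$c\,(1-AX+X^2)(1+BX+X^2)\equiv u\,(1-X^2)^2\pmod{(q-1)\mathcal O[X]}.$$

The constant terms give c ≡ u, so c is a unit. The coefficients of X and X² then give

$$A-B\equiv0,\qquad AB\equiv4\pmod{(q-1)\mathcal O}.$$

Put U_i = (q_i − 1)²/q_i for i = 0, 1. Then

$$U_0+U_1=AB-4,\qquad U_0U_1=(A-B)^2 .$$

So U₀/(q − 1) and U₁/(q − 1) are the roots of a monic polynomial over 𝒪. Hence they lie in 𝒪.

By §4, q_i = pⁿ for an integer n ≥ 0. Letting ℓ vary, we conclude that p^e − 1 divides (pⁿ − 1)². Put g = gcd(n,e). Since gcd(pⁿ − 1, p^e − 1) = p^g − 1, it follows that p^e − 1 divides (p^g − 1)².

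If g < e, then g ≤ e/2, and so 0 < (p^g − 1)² < p^e − 1. This is impossible. Hence e divides n, and q_i is an integral power of q. ∎

## 6. Proof of Corollary B

Theorem A shows that q_α and q_∗ are integral powers of √q.

(a) If s ≠ 0, a reducibility point is a pole of μ [So25, §1]. At σδ_P^s we have |X| = q^{ns} for a nonzero integer n. So ns ∈ ½ℤ.

(b) We use Heiermann's criterion [He, Cor. 8.7]. A pair (M,τ) is the supercuspidal support of a square-integrable representation exactly when ∏_{α>0} μ^α has a pole of order dim A_M at τ. This is the largest possible order.

Let (M,τ) be the support of π. Let S be the set of α for which μ^α has a pole at τ. The coroots of S span X_*(A_M)⊗ℝ. Otherwise the criterion would hold generically on a positive-dimensional family of twists of τ. But a block contains only finitely many square-integrable representations [Wa, VIII.1.2].

For α ∈ S, choose a nontrivial cocharacter of A_M proportional to the coroot of α. Let a_α be its value at a uniformizer. Write τ = σ⊗χ, with σ the base point for α.

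Since s_α fixes σ and inverts a_α, the element a_α acts on σ by ±1. Also χ(a_α) is an integral power of X(τ), and X(τ) is one of q_α^{±1}, −q_∗^{±1}. So a_α acts on τ by an element of ±q^{ℤ/2}.

The a_α generate a cocompact subgroup of the centre of M. Hence every value of the central character of τ is a root of unity times a rational power of q. The eigenvalues in (b) are such values, because every composition factor of r_Q(π) has supercuspidal support conjugate to (M,τ). ∎

## 7. Proof of Theorem C

### 7.1 Reduction to a divisibility

Let D be the quaternion division algebra over F. Let G(V) be the isometry group of V if V is hermitian, and the general spin group of V if V is skew-hermitian. The derived groups of these are the simply connected groups in Theorem C. By [So25, Theorem C], it suffices to treat G = G(V).

A Levi subgroup has the form ∏ GL_{m_i}(D) × G(V₀). Its roots are proportional to the vectors e_i ± e_j and e_i. So a non-simply-laced component of Σ^∨ has type B_n or C_n. It contains roots β and α in directions e₁ − e₂ and e₁, after renumbering.

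Let ρ be the representation of the first factor GL_m(D). Let t be the number of unramified characters fixing ρ. Let s be the length of the segment of its Jacquet–Langlands transfer. We use the following facts [SSt, Se, MiS].

- We have s ∈ {1,2} and gcd(s,m) = 1, and t divides 2m/s. In particular t is odd if s = 2.
- We have λ(β) = λ*(β) = ts.
- The representation ρ is compactly induced from a representation Λ of an open subgroup 𝐊 that is compact modulo the centre. The maximal compact subgroup K of 𝐊 has a normal pro-p subgroup K¹ with K/K¹ ≅ GL_r(k′). Here r divides m and |k′|^r = q^{ts}.
- We have Λ|_K = Λ₁⊗τ. Here τ is a cuspidal representation of GL_r(k′), and Λ₁|_{K¹} is an irreducible Heisenberg representation, of p-power dimension.
- The group K contains the group T of prime-to-p roots of unity of an unramified extension of F of degree ts inside M_m(D). It maps isomorphically onto a Coxeter torus of GL_r(k′).

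**Proposition 7.1.** The integer t divides 2λ(α) and 2λ*(α).

This implies Theorem C. Indeed, the labels are integers by Theorem A, and t is odd when s = 2. So b = ts divides 2λ(α) and 2λ*(α). Divide all labels by b if b is odd, and by b/2 if b is even. The roots e_i ± e_j then have label 1 or 2, and the other labels are integers. These are the entries of types B_n and C_n in the list of unipotent labels [So25, Table 1].

### 7.2 Proof of Proposition 7.1

By Theorem A we may assume t ≥ 3. Passing to the relevant factor of M_α, we may assume that M = GL_m(D) × G(V₀) is maximal. Choose σ = ρ⊗σ₀ in the inertial class with central character of finite order. In §5.2 take ξ to be the reduced norm on GL_m(D).

By Zsigmondy's theorem there is a prime ℓ modulo which q has order t, unless (q,t) = (2,6). In that exceptional case take ℓ = 7, so that q has order 3. In all cases ℓ is odd and q^t ≡ 1 mod ℓ.

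Let z ∈ T have order ℓ, and let C = ⟨z⟩ act on G by conjugation.

*Step 1: σ has a C-invariant integral coefficient.* For γ ∈ T, consider the function g ↦ tr Λ(γg) on 𝐊, extended by zero. It is a C-invariant finite sum of matrix coefficients of ρ. Its values are algebraic integers, since Λ has finite image.

It suffices to find γ with tr Λ(γ) ∈ 𝒪^×. We can then rescale and multiply by an integral coefficient of σ₀.

Outside the exceptional case take γ = 1. We have

$$\dim\tau=\prod_{0<i<r}(q^{tsi/r}-1).$$

This is prime to ℓ, because gcd(r,s) = 1 and so t divides none of the exponents.

In the exceptional case |T| = 63. Take γ of order 21. Its image in GL_r(k′) is regular, so Green's character formula gives

$$\operatorname{tr}\tau(\gamma)=\pm\sum_{0\le i<r}\theta(\gamma)^{|k'|^i}$$

for a character θ of T. Modulo 𝔪, the value θ(γ) is a cube root of unity ω. The sum is congruent to rω or to −r/2. It is a unit, since r divides 6.

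The space End(Λ₁) has a basis indexed by the Heisenberg quotient of K¹. Conjugation by γ permutes this basis up to scalars. Since γ has order prime to p, every fixed class has a γ-fixed representative. So |tr Λ₁(γ)|² is the number of fixed classes, which is a power of p. Hence tr Λ₁(γ) is also a unit.

*Step 2: choice of H.* Over an algebraic closure, Lie N is the sum of two pieces. The first is a multiple of the standard representation of GL_{2m}. The second is its symmetric or exterior square.

The eigenvalues of z on these pieces have the forms $\epsilon^{q^i}$ and $\epsilon^{q^i+q^j}$, where ϵ is a primitive ℓ-th root of unity. On Lie N⁻ they are the inverses.

If t is odd, then −1 is not a power of q modulo ℓ. So z has no nontrivial fixed points in N or N⁻, and we take H = M.

If t is even, let H be generated by M and the root groups of the second pieces. Then j^H is the j-function for the Siegel Levi subgroup of the hyperbolic group G(D^m ⊕ D^m). That group is an inner form of split Sp_{4m} or GSpin_{4m}.

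In this case s = 1, so ρ transfers to a supercuspidal representation. The μ-function is preserved by this transfer [MuS, Ch]. (The working hypothesis of [Ch] is empty here, since the split Levi subgroup is a product of general linear groups.) By [Sh, Thm. 8.1], its poles occur only at twists by |Nrd|^{±1/2} or |Nrd|^{±1} of unitary representations.

In view of (1), either j^H is constant, or its zeros and poles fall into triples. Each triple consists of a double pole x₀ and two simple zeros x₀q^{±b₀}, with b₀ ∈ {½,1}.

For both parities of t, Proposition 5.3 gives j^G ≡ u j^H modulo 𝔪R.

*Step 3: comparison of divisors.* The reduction of j^G modulo 𝔪 is nonzero. To see this, take an irreducible quotient of the reduction of a lattice in σ. Intertwining operators are functorial and commute with reduction [MT]. So the reduced function is the j-function of that quotient. It is a composite of two nonzero operators between generically irreducible representations, by generic irreducibility modulo ℓ ([Da05], made unconditional in [DHKM]).

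The coordinate X of σ(x) is a unit times x^{t′}, where t′ = deg h_α. Since h_α ∈ M_σ, the nonzero integer t′ is a multiple of t.

Push forward the divisors on $\overline{\mathbb F}_\ell^\times$ of the two reduced j-functions by the map x ↦ X². For j^H the result is zero, since q^{2t′b₀} ≡ 1 mod ℓ. For j^G, formula (1) gives

$$|t'|\left([q_\alpha^2]+[q_\alpha^{-2}]+[q_*^2]+[q_*^{-2}]-4[1]\right).$$

This must vanish too. So both

$$q_\alpha^2=q^{\lambda(\alpha)+\lambda^*(\alpha)}\qquad\text{and}\qquad q_*^2=q^{\lambda(\alpha)-\lambda^*(\alpha)}$$

are congruent to 1 modulo ℓ.

Outside the exceptional case, t therefore divides λ(α) ± λ*(α). In the exceptional case 3 divides λ(α) ± λ*(α), and hence divides both labels. In either case t divides 2λ(α) and 2λ*(α). ∎
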